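\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Asymptotics of Point Descendants on Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A local limit theorem is proved for the one-point descendant invariants of an arbitrary Fano manifold, viewed as a function of the curve class. It gives their exact growth along every rational ray interior to the cone of free rational curves, with a power law governed by the sum of the dimension and the Picard number. No mirror is used, and the spaces of rational curves may have excess dimension. The asymptotics of the quantum period follow, and with them the exponential concentration predicted by Hu, Ke and Lu.
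\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our aim here is to determine how the point descendants
\[
G_\beta=\int_{[\overline M_{0,1}(X,\beta)]^{\rm vir}}
\psi^{|\beta|-2}\operatorname{ev}^*[{\rm pt}],
\qquad |\beta|=-K_X\cdot\beta,
\]
of a complex Fano manifold $X$ behave as the numerical class $\beta$ becomes large. We write $n$ for the dimension and $\rho$ for the Picard number, and we put $G_0=1$ and $G_\beta=0$ for other classes of degree less than two. If $X$ is toric, with invariant divisors $D_1,\dots,D_{n+\rho}$, then $G_\beta=1/\prod(D_i\cdot\beta)!$ by Givental's theorem \cite{givental-toric}. For $\beta$ positive on every $D_i$, Stirling's formula then gives
\[
G_{k\beta}\sim C_\beta\,\frac{T_\beta^{\,k}}{(k|\beta|)!}\;k^{-(n+\rho-1)/2}
\qquad(k\to\infty).
\]
We show that this law holds on every Fano manifold, for the classes interior to the cone of free curves and lying in the lattice which these curves generate. We also show that among the classes of a given large degree the invariants follow a Gaussian distribution.

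The published results in this direction rely on explicit formulas or on mirrors, and mostly concern the sums $G_d=\sum_{|\beta|=d}G_\beta$, the coefficients of the quantum period. Coates, Kasprzyk and Veneziale \cite{ckv} found $d!\,G_d\sim CT^dd^{-n/2}$ for weighted projective spaces and toric varieties of rank two. Given a suitable Laurent polynomial mirror with nonnegative coefficients, one can use Galkin's interpretation of the period as a random walk; see \cite{ghikls,hkl}. Hu, Ke and Lu \cite{hkl} prove in that case that the terms of the quantum period concentrate exponentially, and following Hugtenburg \cite{hugtenburg} they predict this in general. For arbitrary $X$, the positivity of the $G_\beta$ is due to OpenAI \cite{openai} (with a lower bound, in pseudoindex at least two) and to Wu \cite{wu}. We construct a random walk directly from the rational curves on $X$.

In Section \ref{sec:poly} we express $G_\beta$ as the multiplicity of a cone of polynomials; this is the argument of \cite{openai,wu} in affine form. Section \ref{sec:contact} introduces the loci of curves having prescribed contact with a valuation, which are global versions of the contact loci of \cite{elm}.

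Section \ref{sec:boundary} contains the main geometric step. A natural hyperplane section of a contact locus is a sum of contact loci, with coefficients which do not depend on the class or on the component. We never describe the curves which bubble off, and this is why excess dimension causes no difficulty. In Section \ref{sec:paths} we iterate the formula, write $G_\beta$ as a positive sum over paths of valuations, and show that long excursions from the trivial valuation are rare. Raising contact one step at a time is familiar from Gathmann's work \cite{gathmann}, and the path sum is in the spirit of Knutson's closure chains \cite{knutson}.

In Section \ref{sec:two} we study curves through two general points, using a form of the divisor relations of Lee and Pandharipande \cite{lp}. The symmetry between the two points shows that our walk is recurrent. In Section \ref{sec:limit} the same symmetry determines the exponent, and we obtain the local limit theorem. The consequences for rays and for the quantum period are collected in Section \ref{sec:cons}.

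\section{Polynomial curves on the cone}
\label{sec:poly}

We use the following standard facts about a Fano manifold $X$ of positive dimension. Every rational curve through a very general point is free. Any finite jet of a curve in $X$ is realized at $0$ by a nonconstant map $\PP^1\to X$ with any prescribed value at $\infty$ (see \cite{kollar}). The classes of free rational curves generate a lattice $\Lambda$ of rank $\rho$ \cite[Lemma 2.2]{wu}. We denote by $r$ the greatest common divisor of their degrees.

Give the coordinates of an affine space positive rational weights. The \emph{multiplicity} of a homogeneous subvariety $Z$ of dimension $k$ is
\[
e(Z)=\lim_{w\to\infty}k!\,w^{-k}\dim\C[Z]_{\le w}.
\]
We extend it linearly to cycles. It is multiplicative in products, and has the following properties.
\begin{itemize}
\item[(M1)] If $\phi\ne0$ is a rational function of weight $w$ on $Z$, then $e(\operatorname{div}\phi)=w\,e(Z)$.
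\item[(M2)] If the weights lie in $[w_0,w_1]$, then $w_1^{-k}\deg Z\le e(Z)\le w_0^{-k}\deg Z$.
\item[(M3)] In the common zero set on $Z$ of homogeneous polynomials of weight at most $w$, the components of codimension $c$ have total multiplicity at most $w^ce(Z)$.
\end{itemize}
The last is B\'ezout's inequality, and follows from (M1) by induction.

Choose $m$ with $-mK_X$ very ample, and let $Y\subset V$ be the affine cone over the corresponding embedding. Let $Q_d$ be the variety of polynomials
\[
y(t)=y_0+y_1t+\dots+y_{md}t^{md}
\]
with values in $Y$. A nonzero $y$ defines a map $f_y:\PP^1\to X$. We call $y$ \emph{regular} if $y_{md}\ne0$ and $y$ has no zeros; then $f_y$ has degree $d$. We put $\tau=t^m$. All subvarieties of $Q_d$ considered below are invariant under the torus which rescales $y$ and $t$.

An irreducible $Z\subset Q_d$ is \emph{dominant} if $y\mapsto y_{md}$ maps it dominantly to $Y$. We let $g(Z)$ be the multiplicity of a general fiber of this map, where $y_i$ has weight $d-i/m$. Thus $g(Z)=0$ unless $Z$ is dominant, and $g(\tau Z)=g(Z)$. Let $W_\beta\subset Q_{|\beta|}$ be the closure of the set of regular $y$ with $f_y$ free of class $\beta$, and let $W_0=Y$.

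\begin{lemma}
\label{limits}
Let $y\ne0$ be a limit of regular polynomials, and suppose that $f_y$ passes through a very general point.
\begin{itemize}
\item[(a)] We have $y=p^my'$, where $p\in\C[t]$ is monic and $y'$ has no zeros. Given $f_y$, the possible $p$ of degree $e$ depend on at most $e/2$ parameters.
\item[(b)] Such limits of degree $md$, with a given very general leading coefficient (or constant term), depend on at most $d$ parameters. Those with a zero depend on fewer than $d$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the stable limit of the graphs. A tree of degree $k$ attached at a point gives a zero of order $mk$ there. Curves of degree one are not free, so they sweep out a proper closed subset of $X$. The simple roots of $p$ lie in its preimage under $f_y$, which is finite. This proves (a). Part (b) follows, because free maps of degree $d-e$ with one value prescribed depend on $d-e$ parameters.
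\end{proof}

\begin{proposition}
\label{descendant}
For every $\beta$ we have $g(W_\beta)=m^{|\beta|}G_\beta$.
\end{proposition}

\begin{proof}
Put $d=|\beta|>0$. Consider the stable maps to $X\times\PP^1$ of class $(\beta,1)$ which have no bubble over $\infty$ and take a given very general value there. Replacing bubbles by zeros defines a proper $\C^*$-equivariant morphism from this space to a fiber of $y\mapsto y_{md}$ \cite[Lemma 2.6]{lly}. Over the regular polynomials it is an isomorphism, and the space is unobstructed of dimension $d$. The rest of the image has smaller dimension by Lemma \ref{limits}. Hence the equivariant virtual class pushes forward to the class of the fiber of $W_\beta$.

The only fixed maps are the constant section with a bubble of class $\beta$ over $0$, and the virtual normal bundle has Euler class $z(z-\psi)$. By virtual localization \cite{gp}, the multiplicity for the weights $md-i$ is therefore $G_\beta$. Dividing the weights by $m$ multiplies it by $m^d$.
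\end{proof}

\section{Contact loci}
\label{sec:contact}

By a \emph{valuation} we mean either the trivial valuation $O$ of $\C(X)$, or $v=q\ord_E$, where $q$ is a positive integer and $E$ is a prime divisor on a smooth model $\widehat X\to X$. The log discrepancy is $A(O)=0$ in the first case and $A(v)=q(1+\ord_EK_{\widehat X/X})$ in the second.

Let $E^\circ$ be the smooth part of $E$ minus the other exceptional divisors. Near a point of $E^\circ$ choose coordinates $x_1,\dots,x_n$ with $E=\{x_1=0\}$, and a lift $\iota$ of $\widehat X\to X$ to $Y\setminus0$. Put
\[
\Phi_v(t,s)=s_0\,\iota(t^qs_1,s_2,\dots,s_n),\qquad s_0s_1\ne0 .
\]
For the trivial valuation put $\Phi_O(t,s)=s\in Y\setminus0$. In both cases the Jacobian of $\Phi_v$ with respect to $s$ is $t^{A(v)}$ times a unit.

\begin{definition}
A germ $y(t)$ in $Y$ has \emph{type $v$} if $y(t)=\Phi_v(t,\phi(t))$ for a holomorphic $\phi$, in one of these charts. Its \emph{initial value} is $\phi(0)$. The \emph{contact locus} $W_\beta(v)$ is the union of the dominant components of the closure of the set of regular polynomials of class $\beta$ and type $v$.
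\end{definition}

The initial values form an irreducible variety $N_v$ of dimension $n+1$, namely a $(\C^*)^2$-bundle over $E^\circ$, or $Y\setminus0$. Note that $W_\beta(O)=W_\beta$.

Regular polynomials in $Q_d$ are the sections of a bundle over $\PP^1$ with fiber $Y\setminus0$. Use the charts $\Phi_v$ to replace the fiber over $0$ by $N_v$. The sections of the resulting smooth fibration are the regular polynomials of type $v$, and their normal bundles have rank $n+1$ and degree $d-A(v)$. For the general member of a dominant family the normal bundle is generically generated by sections, hence nef. Therefore $W_\beta(v)$ is contained in $W_\beta$, and is empty or of pure dimension
\begin{equation}
\label{dimW}
\dim W_\beta(v)=|\beta|+n+1-A(v).
\end{equation}

\begin{lemma}
\label{type}
Let $Z\subset W_\beta$ be irreducible and dominant. Write its general member as $y=\tau^jp^my'$, with $y'$ regular and $p$ monic of degree $e$, $p(0)\ne0$. Then there is a valuation $v$ such that $y'$ has type $v$, the initial values of the germs $\tau^{-j}y$ are dense in $N_v$, and
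\[
\dim Z\le|\beta|+n+1-j-A(v)-e/2 .
\]
\end{lemma}

\begin{proof}
Evaluation embeds $\C(X)$ in $\C(Z)(t)$. Let $v$ be the restriction of $\ord_{t=0}$. The restriction of a divisorial valuation is trivial or divisorial, by Abhyankar's inequality and \cite[Lemma 2.45]{km}. In the second case the general $f_y$ meets $E$ to order $q$ at a general point, and the torus acts transitively on the fibers of $N_v\to E^\circ$. In the first case $y_0$ is general in $Y$. The inequality follows from (\ref{dimW}) and Lemma \ref{limits}(a).
\end{proof}

\begin{example}
\label{point}
Let $x\in X$ be very general. A dominant component of the locus $f_y(0)=x$ in $W_\beta$ has dimension $|\beta|+1$. Its valuation is therefore centered at $x$ and has log discrepancy at most $n$, so it is the order of vanishing $\ord_x$. Thus $W_\beta(\ord_x)$ contains all maps of class $\beta$ which send $0$ to $x$ and $\infty$ to a second very general point.
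\end{example}

\section{A formula for the boundary of a contact locus}
\label{sec:boundary}

We shall cut $W_\beta(v_0)$ by the function $\lambda(y_0)$, where $\lambda$ is a linear form on $V$ which does not vanish identically on the center of $v_0$. There are two cases, which we treat together.

In \emph{Case I} the valuation $v_0$ is arbitrary, $a=0$, and $\cN_\beta=\cN_{\beta,0}$ is the normalization of $W_\beta(v_0)$.

In \emph{Case II} we take $v_0=\ord_x$ with $x$ very general, and we fix $a\ge0$ and a bound $d_0$ for $|\beta|$. Give the coordinates of $y_i/\lambda(y_0)$, $1\le i\le md_0$, the weight $i/m$. Let $\cL$ be the linear system spanned by their monomials of a sufficiently divisible weight $R$. Let $\cN_\beta$ be the normalized graph of the rational map which $\cL$ defines on $W_\beta(v_0)$. On $\cN_\beta$ the system $\cL$ consists of a fixed polar divisor, which we write as $R\Delta$, and a moving part without base points. Choose general $\pi_0,\dots,\pi_a\in\cL$, and let $\cN_{\beta,a}$ be the intersection of the moving parts of $\pi_1,\dots,\pi_a$.

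In either case let $D$ be the divisor of $\lambda(y_0)$ on $\cN_\beta$. Restrict $D$ and $\Delta$ to $\cN_{\beta,a}$, push forward to $Q_{|\beta|}$, and keep the dominant components. Call the resulting cycles $D_\beta$ and $\Delta_\beta$.

\begin{proposition}
\label{boundary}
There are numbers $\kappa(\gamma,v)\ge0$, independent of $\beta$, such that
\[
D_\beta=\sum_{\gamma,v}\kappa(\gamma,v)\,\tau^{|\gamma|}W_{\beta-\gamma}(v).
\]
They vanish unless $\gamma$ is effective or zero and $|\gamma|+A(v)=A(v_0)+a+1$. In Case II there is a similar formula for $\Delta_\beta$, with coefficients $\kappa'(\gamma,v)\ge0$ satisfying
\[
(a+1)\kappa'\le\kappa\le|\gamma|\kappa' .
\]
In particular only valuations with $A(v)\le n$ occur in Case II.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $D_\beta$, let $y\in Z$ be general, and let $j$, $e$, $v$ be as in Lemma \ref{type}. A \emph{branch} at $y$ is a point over $y$ on a component of $D\cap\cN_{\beta,a}$ which is generically finite over $Z$.

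By normality and Bertini's theorem, $\cN_\beta$ is smooth at a branch $P$, and has analytic coordinates $(s,u,\eta,w)$ there with the following properties. We have $\lambda(y_0)=\eta^k$ and $u_i=\pi_i/\pi_0$. The locus $u=\eta=0$ maps isomorphically to the germ of $Z$, and on it $s$ is the initial value. All points with $\eta\ne0$ are regular polynomials of type $v_0$, forming a holomorphic family of sections of the fibration of Section \ref{sec:contact}. In Case II, let $k'$ be the coefficient of $\Delta$ along $\eta=0$. The coefficients of $Z$ in $D_\beta$ and $\Delta_\beta$ are the sums of $k$ and of $k'$ over the branches at $y$.

\emph{Step 1: gluing a branch to another curve.} A \emph{slice} at $P$ is a germ of a map
\[
\sigma(s,u,\theta)=(s',u',\theta^N,w)
\]
into these coordinates, centered at $P$, with $u'=u$ when $\theta=0$ and $s'=s$ when $u=\theta=0$. For fixed $N$ the slices form a convex set. Let $F(t;s,u,\theta)$ be the polynomial at the point $\sigma(s,u,\theta)$. Then
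\[
F(t;s,0,0)=\tau^j\Phi_v(t,\phi_s(t)),\qquad \phi_s(0)=s .
\]
So $(t,s)\mapsto(t,\phi_s(t))$ is a change of coordinates in the chart $\Phi_v$.

Let $Z''$ be any component of any $\tau^jW_{\beta''}(v)$ (with $j+|\beta''|\le d_0$ in Case II). By Lemma \ref{type} there is a general $y''\in Z''$ with the same initial value as $y$. Consider a neighborhood of the section $\tau^{-j}y''$ of the fibration of Section \ref{sec:contact}. It is made of a piece with coordinates $(t,s)$ over a small disc, glued by $F(t;s,0,0)$ to a neighborhood of $y''$ over the complement of a smaller disc. Gluing by $F(t;s,u,\theta)$ instead gives a deformation of this manifold.

The section has nef normal bundle, so $H^1$ of that bundle vanishes. By Kodaira's stability theorem \cite{kodaira}, the nearby sections of the deformed manifolds form a smooth germ $B=B(\sigma,y'')$, submersive over the space of $(u,\theta)$. A point of $B$ gives a polynomial in $Q_{j+|\beta''|}$ whose germ at $0$ is
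\begin{equation}
\label{substitution}
F(t;\xi(t),u,\theta)
\end{equation}
for a holomorphic $\xi$. The locus $u=\theta=0$ is the germ of $Z''$. We read off three properties from (\ref{substitution}).

First, $\lambda(y_0)=\theta^{Nk}$ on $B$.

Second, the points with $\theta\ne0$ are regular of type $v_0$, since the form $\Phi_{v_0}(t,\phi)$ survives the substitution $s=\xi(t)$. Their class is $\beta''+\gamma$, where $\gamma$ is the class, of degree $j$, which bubbles off at $0$ in the family $F$. Indeed the intersection number of the disc (\ref{substitution}) with a divisor avoiding $f_y(0)$ does not change when $\xi$ is deformed to a constant.

Third, in Case II the system $\cL$ has a pole of order $RNk'$ along $\theta=0$, and the functions $\pi_i/\pi_0$ are holomorphic on $B$ and equal to $u_i$ when $\theta=0$. To see this, extract a root of $\theta$ and put $\epsilon=\theta^{Nk'/m}$. By the definition of $k'$,
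\[
\Psi(t;s,u,\theta)=\theta^{-Nk}F(\epsilon t;s,u,\theta)
\]
is holomorphic, and is not constant in $t$ when $\theta=0$. The same rescaling turns (\ref{substitution}) into $\Psi(t;\xi(\epsilon t),u,\theta)$. At $\theta=0$ this is $\Psi(t;\xi(0),u,0)$, which proves the assertion.

\emph{Step 2: dimensions.} Take for $\beta''$ the class of $f_y$. The equations $\pi_i/\pi_0=0$, $1\le i\le a$, define a smooth subgerm of $B$. Its image lies in the image of $\cN_{\beta''+\gamma,a}$, and has an irreducible Zariski closure which strictly contains $Z''$. By (\ref{dimW}) this gives
\[
j+A(v)\ge A(v_0)+a+1 .
\]
On the other hand $\dim Z=|\beta|+n-A(v_0)-a$, so Lemma \ref{type} gives
\[
j+A(v)+e/2\le A(v_0)+a+1 .
\]
Hence $e=0$, equality holds, and $Z$ is a component of $\tau^jW_{\beta-\gamma}(v)$.

\emph{Step 3: multiplicities.} Let $Z''$ be arbitrary again. The germ $B$ maps to $W_{\beta''+\gamma}(v_0)$, or to the graph in Case II. This map is finite, since on the fiber through the center we have $\theta=0$ and then $u=0$. The dimensions agree by Step 2, so the map lifts to $\cN_{\beta''+\gamma}$ and sends the center to a branch $P''$ at $y''$.

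The branch $P''$ does not depend on $\sigma$. Indeed it is unchanged when $\theta$ is replaced by a power, and along a segment of slices it varies continuously in a finite set. Taking $N=1$, we see that the integer $k$ of $P''$ divides that of $P$, and that the two branches have the same ratio $k'/k$.

By Step 2 we may apply the same construction from $y''$ to $y$. We claim that it sends $P''$ back to $P$. A section of the submersion $(\xi(0),u,\theta)$ on $B$ gives a slice $\sigma''$ at $P''$, whose polynomials have the form (\ref{substitution}). A further substitution preserves this form. Therefore $B(\sigma'',y)$ maps to $B(\sigma,y)$, compatibly with the maps to $\cN_\beta$. But $B(\sigma,y)$ contains $\sigma$ itself, as the locus where $\xi$ is constant, so its center maps to $P$. This proves the claim.

By symmetry, the branches at $y$ and at $y''$ are in bijection, with the same $k$ and $k'$. So the coefficients depend only on $\gamma$ and $v$.

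\emph{Step 4: the inequalities.} In Case II let $md_1$ be the degree in $t$ of $\Psi$ at $\theta=0$. These polynomials have a fixed constant term over $x$. By Lemma \ref{limits}(b) they depend on at most $d_1-1$ parameters modulo rescaling $t$. The functions $u_1,\dots,u_a$ are independent on them, so $d_1\ge a+1$. Since $\theta^{-Nk}\epsilon^{md_1}y_{md_1}$ does not vanish at $\theta=0$, we have $k\ge d_1k'$. Since $y_{mj}$ does not vanish there and $\Psi$ is holomorphic, we have $k\le jk'$.
\end{proof}

\section{Paths of valuations}
\label{sec:paths}

Choose a linear form $\lambda$ for each valuation once and for all. Case I of Proposition \ref{boundary} then gives, for each $v_0$, a set of \emph{steps} $v_0\to v$. Each has a class $\gamma$ and a coefficient $\kappa>0$. The class of a \emph{path} $v_0\to\dots\to v_\ell$ is the sum of the classes of its steps, and its coefficient is the product of their coefficients. Writing $A_i=A(v_i)$, the first $i$ steps have total degree
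\[
j_i=A_0+i-A_i .
\]

On $\tau^jW_{\beta-\gamma}(v)\subset Q_{|\beta|}$ the function $\lambda(y_{mj})$ has weight $|\beta|-j$. Apply (M1) repeatedly until the fibers have dimension zero. The only contact locus with such a fiber is $W_0$. We obtain
\begin{equation}
\label{pathsum}
g(W_\beta(v))=\sum\frac{\kappa(\text{path})}{\prod_{i=0}^{\ell-1}(\ell-i+A_i)},
\qquad \ell=|\beta|-A(v),
\end{equation}
where the sum is over the paths of class $\beta$ from $v$ to $O$.

\begin{example}
Let $X=\PP^n$ and $m=1$, and take for the forms $\lambda$ the $(n+1)$st powers of the coordinates. The path from $O$ runs through the blowups of linear spaces of codimension $1,\dots,n$, and then returns to $O$ with the class of a line. Every coefficient is $n+1$. In $k$ times the class of a line, (\ref{pathsum}) gives $1/k!^{\,n+1}$. Note that the $A_i$ have mean $n/2$.
\end{example}

Fix $\omega\in N^1(X)_\R$. A path of class $\gamma$ is given the \emph{weight} $w=\kappa e^{\omega\cdot\gamma}$. Put
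\[
g_d(v)=\sum_{|\beta|=d}e^{\omega\cdot\beta}g(W_\beta(v)),\qquad
c_d=d!\,g_d(O),\qquad \Theta=\limsup c_d^{1/d}.
\]
Repeating a path from $O$ to $O$ shows that $\Theta>0$. The fibers defining $g_d(O)$ are components of a zero set of equations of weight at most a constant times $d$. The ambient affine space has dimension $M=md\dim V$ and multiplicity at most $(3/d)^M$. Hence $\Theta<\infty$ by (M3). Clearly $\Theta$ is continuous in $\omega$.

In the rest of this section we consider valuations with $A(v)$ below a fixed bound. The positive constants $C$, $c$, $L$ depend on that bound but not on $v$, and they may be chosen locally uniformly in $\omega$.

By Newton's lemma, a germ in $Y$ congruent modulo $t^{2A(v)+1}$ to a germ of type $v$ is itself of type $v$. Let $J_v\subset V^{2A(v)+1}$ be the closure of the set of these truncations. It is irreducible, and we write $\deg v$ for its degree. For $Z\subset Q_d$ let $e_s(Z)$ be the multiplicity of $Z$ itself, where $y_i$ now has weight $s+i/m$.

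\begin{lemma}
\label{bezout}
There is a positive integer $s$, independent of the bound on $A(v)$, such that:
\begin{itemize}
\item[(a)] $g_d(v)\le C\deg v\cdot d^{A(v)}g_d(O)$ for $d\ge C$;
\item[(b)] $g_d(v)\ge c\deg v$ for some $d$ with $A(v)<d\le L$;
\item[(c)] $\sum_{|\beta|=d}e^{\omega\cdot\beta}e_s(W_\beta(v))\le C\deg v\cdot g_{d+s-1}(O)$ for all $d$.
\end{itemize}
\end{lemma}

\begin{proof}
Each component $Z$ of $W_\beta(v)$ is a component of the set of $y\in W_\beta$ with truncation in $J_v$. Indeed, let $Z'\supset Z$ be a component of that set, with valuation $v'$. Then $v'\le v$ on all ideal sheaves because $Z\subset Z'$. Also $v'\ge v$, because the general germ in $Z'$ is a limit of germs of type $v$. So $v'=v$ and $Z'=Z$.

Now cut $W_\beta\times J_v$ by the linear equations identifying the truncations. Applied to the fibers, where these equations have weights between $d/2$ and $d$, (M2) and (M3) give (a). Applied to the total spaces they give, for any fixed $s\ge1$,
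\begin{equation}
\label{es}
e_s(W_\beta(v))\le C\deg v\cdot e_s(W_\beta).
\end{equation}

The pairs consisting of a jet of bounded order and a point of $X$ are covered by countably many constructible sets, one for each positive degree of an interpolating map. Finitely many of these suffice. Hence for some $\beta$ of bounded positive degree, the truncations of the general fiber of $W_\beta(v)$, multiplied by the units of $\C[t]/t^{2A(v)+1}$, are dense in $J_v$. So $\deg v$ is at most a constant times the degree of that fiber, and (M2) gives (b).

The substitution $y=\lambda(y_0)y'$ embeds the coordinate ring of $W_\beta(\ord_x)$ in a polynomial ring in one variable over that of the subvariety $\lambda(y_0)=1$. Reversing the coefficients identifies this subvariety with a union of components of a general fiber of $W_\beta$. Thus $e_1(W_\beta(\ord_x))\le g(W_\beta)$. By (b) and (\ref{pathsum}) there is a path from $\ord_x$ to $O$. Let $\gamma_0$ be its class, and put $s=|\gamma_0|+1$. Applying (M1) along this path and discarding the other terms gives
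\[
c\,e_s(W_\beta)\le e_1(W_{\beta+\gamma_0}(\ord_x))\le g(W_{\beta+\gamma_0}).
\]
Together with (\ref{es}) this proves (c).
\end{proof}

A \emph{first passage} from $v$ is a path of positive length from $v$ to $O$ which does not visit $O$ in between. For $v=O$ we call it an \emph{excursion}. Let $f_\ell(v)$ be the total weight of the first passages of length $\ell$. Put
\[
h(v)=\sum_\ell f_\ell(v)\Theta^{-\ell}\quad(v\ne O),\qquad h(O)=1,\qquad
\Sigma=\sum_\ell f_\ell(O)\Theta^{-\ell}.
\]

\begin{lemma}
\label{harmonic}
We have $\Sigma\le1$ and $c_d\le\Theta^d$. For $v\ne O$,
\[
c\deg v\le\sum_{\ell\le L}f_\ell(v)\Theta^{-\ell}\le h(v)\le C\deg v .
\]
\end{lemma}

\begin{proof}
By (\ref{pathsum}), $g_d(v)\ge\sum_\ell f_\ell(v)d^{-\ell}g_{d-A(v)-\ell}(O)$. For fixed $\ell_0$ and large $d$, Lemma \ref{bezout}(a) turns this into
\[
(1-o(1))\sum_{\ell\le\ell_0}f_\ell(v)\,c_{d-A(v)-\ell}\le C\deg v\cdot c_d .
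\]
For $v=O$ the right side may be replaced by $c_d$. Multiply by $z^d$ with $0<z<1/\Theta$, and sum over all large $d$. Letting $z\to1/\Theta$ and $\ell_0\to\infty$ gives $h(v)\le C\deg v$ and $\Sigma\le1$.

Since $\Sigma\le1$, the paths of length $d$ from $O$ to $O$ have total weight at most $\Theta^d$. By (\ref{pathsum}) this weight is at least $c_d$. The remaining inequality follows from (\ref{pathsum}) and Lemma \ref{bezout}(b).
\end{proof}

\begin{proposition}
\label{tails}
For every $\nu$ there is a constant $C_\nu$ with $f_\ell(v)\Theta^{-\ell}\le C_\nu h(v)\ell^{-\nu}$.
\end{proposition}

\begin{proof}
Fix a large $M$, and call the time $i$ \emph{low} if $A_i\le M$. For $v\ne O$, give a first passage the probability $w\Theta^{-\ell}/h(v)$. This defines a Markov chain which stops at $O$. By Lemma \ref{harmonic} for the bound $M$, at each low time the chain has probability at least $c$ of stopping within $L$ steps. So the first passages with more than $\sqrt\ell$ low times contribute at most $Ch(v)e^{-c\sqrt\ell}$. For $v=O$ the same follows by summing over the first step.

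For the other paths put $d=A(v)+\ell$. Apply (M1) to $e_s$ along each first passage of length $\ell$, discarding all other terms. The paths end at $\tau^dY$, and $e_s(\tau^dY)\ge(s+d)^{-n-1}$. Lemmas \ref{bezout}(c) and \ref{harmonic} give
\[
\sum\frac{w}{\prod_{i<\ell}(s+j_i)}\le Ch(v)\,\ell^{n+1}\frac{\Theta^\ell}{d!},
\]
and therefore
\[
\sum w\Theta^{-\ell}\prod_{i<\ell}\frac{s+A_0+i}{s+A_0+i-A_i}\le Ch(v)\,\ell^{s+n+1}.
\]
Each factor in the product is at least $1$, and is at least $1+M/(s+A_0+i)$ if $i$ is not low. On a path with at most $\sqrt\ell$ low times the product is thus at least $c\,\ell^{M/2}$. It remains to take $M\ge2(\nu+s+n+1)$.
\end{proof}

\section{Curves through two general points}
\label{sec:two}

We now use Case II. For $a,b\ge0$ put
\[
H_{a,b}=R^{-a}\sum_{|\beta|=a+b+n+1}e^{\omega\cdot\beta}g(\cN_{\beta,a}),
\]
where $\cN_{\beta,a}$ is pushed forward to $Q_{|\beta|}$. The fibers here have dimension $b+1$. Cut them by $b$ general forms of weight $R$. What remains is a finite set of $\C^*$-orbits of regular polynomials, and the closure of each has multiplicity $m$ divided by the order of its stabilizer.

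By Example \ref{point}, $R^{a+b}H_{a,b}$ is thus a weighted count of the maps, modulo rescaling, which send $0$ and $\infty$ to two very general points and satisfy $a$ general conditions of weight $R$ at $0$ and $b$ at $\infty$. This is an intersection number of classes pulled back from two weighted projective spaces. Hence $H_{a,b}$ does not depend on $d_0$ or $R$, and $H_{a,b}=H_{b,a}$.

Let $d=a+b+n+2$ and $P_{a,b}=H_{a+1,b}+H_{a,b+1}$. On the fibers of $\cN_{\beta,a}$ with $|\beta|=d$, a further general member of $\cL$ has weight $-R$, and $\lambda(y_0)$ has weight $d$. So (M1) and Proposition \ref{boundary} give
\begin{equation}
\label{twopoint}
P_{a,b}=\sum_v\alpha'_v\,g_{b+1+A(v)}(v),\qquad
d\,H_{a,b+1}=\sum_v\alpha_v\,g_{b+1+A(v)}(v).
\end{equation}
Here $\alpha_v=R^{-a}\sum_\gamma\kappa(\gamma,v)e^{\omega\cdot\gamma}$, the $\alpha'_v$ are formed likewise from $\kappa'$, and $A(v)\le n$. The coefficients depend on $a$. They may be taken the same for any finite set of values of $b$, since $d_0$ is arbitrary.

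When $P_{a,b}\ne0$ put $\delta(a,b)=d\,H_{a,b+1}/P_{a,b}$. Then
\begin{equation}
\label{delta}
a+1\le\delta(a,b)\le a+n+1,\qquad \delta(a,b)+\delta(b,a)=d .
\end{equation}
In particular we always have
\begin{equation}
\label{ratio}
H_{a+1,b}\ge\frac{b+1}{a+n+1}\,H_{a,b+1}.
\end{equation}

\begin{proposition}
\label{recurrent}
We have $\Sigma=1$.
\end{proposition}

\begin{proof}
Suppose that $\Sigma<1$, and put $x_d=c_d\Theta^{-d}$ and $\bar x_d=\sup_{k\ge d}x_k$. The excursion length has all moments by Proposition \ref{tails}. Summing over the number of excursions shows that $x_d$ decays faster than every power of $d$. We shall prove that it decays exponentially, contrary to the definition of $\Theta$.

Write $\preceq$ for an inequality up to a polynomial factor in $a+b$, and let $a$ and $b$ be large. Put $S_a=\sum_v\alpha'_v\deg v$. By (\ref{twopoint}) and Lemma \ref{bezout}(a),(b),
\[
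P_{a,b}\preceq S_a\,\frac{\Theta^b\bar x_b}{b!},\qquad
S_a\le C\sum_{b'<L}P_{a,b'}=C\sum_{b'<L}P_{b',a}.
\]
The second inequality holds for all $a$, so it bounds the $S_{b'}$ with $b'<L$ by a constant. Applying the first to $P_{b',a}$, we conclude that
\[
P_{a,b}\preceq\frac{\Theta^{a+b}\,\bar x_a\bar x_b}{a!\,b!}.
\]

In the other direction, let $d=a+b+n+2$. Then $H_{0,a+b+1}=g_d(\ord_x)$, and the path of class $\gamma_0$ shows that $g_{d-s+1}(O)\preceq g_d(\ord_x)$. By (\ref{ratio}),
\[
\binom{a+b}{a}g_{d-s+1}(O)\preceq H_{a,b+1}\le P_{a,b}.
\]
Taking $|a-b|\le1$, we obtain $x_d\le d^C\bar x_{d/2-C}^{\,2}$ for large $d$. The numbers $z_d=\sup_{k\ge d}k^{C+1}x_k$ therefore satisfy $z_d\le z_{d/2-C}^2$ for large $d$. Since they tend to zero, they decay exponentially.
\end{proof}

\section{The local limit theorem}
\label{sec:limit}

By Proposition \ref{recurrent}, the weights $w\Theta^{-\ell}$ form a probability distribution on the excursions. The length $\ell$ has all moments. The class $\gamma$ is effective of degree $\ell$, so its norm is $O(\ell)$, and $A_i\le\ell$ throughout the excursion. By (\ref{pathsum}), the nonempty sums of classes of excursions are exactly the free classes. Hence the classes of excursions generate $\Lambda$. Put
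\[
\mu=\frac{\E\sum_{i<\ell}A_i}{\E\,\ell},\qquad
\bar\beta=\frac{\E\,\gamma}{\E\,\ell}.
\]

\begin{lemma}
\label{llt}
There are $C,C'>0$ and a positive definite quadratic form $\mathfrak q$ on the real classes of degree zero such that, uniformly for $\beta\in\Lambda$ of degree $d\to\infty$,
\[
d!\,e^{\omega\cdot\beta}g(W_\beta)
=\Theta^dd^{-\mu-(\rho-1)/2}\bigl(Ce^{-\mathfrak q(\beta-d\bar\beta)/d}+o(1)\bigr).
\]
Moreover $c_d\sim C'\Theta^dd^{-\mu}$ for $d$ divisible by $r$.
\end{lemma}

\begin{proof}
Take independent excursions, and let $\gamma^{(k)}$ be the sum of the first $k$ classes. Read each excursion backwards, as $A_{\ell-1},\dots,A_0$, and concatenate the results into a sequence $B_1,B_2,\dots$. Put $\Pi_d=d^\mu\prod_{i\le d}(1+B_i/i)^{-1}$. Then (\ref{pathsum}) says that
\begin{equation}
\label{expectation}
d!\,e^{\omega\cdot\beta}g(W_\beta)
=\Theta^dd^{-\mu}\,\E\bigl[\Pi_d\,;\ \gamma^{(k)}=\beta\text{ for some }k\bigr].
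\end{equation}

Let $U(\beta)$ be the probability of the event in brackets. Allow the walk to stand still with probability $1/2$. This doubles the expected number of visits to $\beta$, and makes the walk aperiodic on $\Lambda$. By the local central limit theorem \cite[Theorem 22.1]{br}, its distribution after $k$ steps is uniformly within $O(k^{-(\rho+1)/2})$ of the Gaussian density. Only the $k$ within $d^{2/3}$ of $2d/\E\,\ell$ matter. Summing over them gives
\begin{equation}
\label{green}
U(\beta)=d^{-(\rho-1)/2}\bigl(c\,e^{-\mathfrak q(\beta-d\bar\beta)/d}+o(1)\bigr)
\end{equation}
uniformly, with $c>0$ and $\mathfrak q$ positive definite.

Since all moments are finite, outside an event of probability $O(N^{-\nu})$ for every $\nu$ we have
\[
B_k\le k^{1/4}\quad\text{and}\quad
\Bigl|\sum_{i\le k}(B_i-\mu)\Bigr|\le k^{2/3}\qquad\text{for all }k\ge N .
\]
Summation by parts then gives $\Pi_d/\Pi_N=1+O(N^{-1/3})$ for all $d\ge N$. So $\Pi_d$ converges almost surely to a positive limit. Since $\Pi_d\le d^\mu$ always, comparing $N$ with $N'\in[N,2N]$ shows also that $\E\,\Pi_N$ converges to a finite limit, which is positive by Fatou's lemma.

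In (\ref{expectation}) we may therefore replace $\Pi_d$ by $\Pi_N$, with $N=\lfloor d^{1/4}\rfloor$. Condition on the excursions needed to determine $B_1,\dots,B_N$. Outside a negligible event their total class is $O(N)$, and such a shift of $\beta$ does not affect (\ref{green}). This proves the first formula. The second is the same argument with classes replaced by their degrees.
\end{proof}

Put $\Gamma_\ell=C'\Theta^\ell\ell^{-\mu}/\ell!$.

\begin{lemma}
\label{uniform}
Uniformly for $A(v)\le n$, as $\ell\to\infty$ with $\ell+A(v)$ divisible by $r$,
\[
g_{\ell+A(v)}(v)=(1+o(1))\,h(v)\,\Gamma_\ell .
\]
For other $\ell$ the left side is zero.
\end{lemma}

\begin{proof}
The last assertion holds because $W_\beta(v)\subset W_\beta$. By (\ref{pathsum}), it shows that a first passage from $v$ has length $k\equiv-A(v)$ modulo $r$.

We may assume $v\ne O$. Split the paths in (\ref{pathsum}) at their first visit to $O$, at time $k$. For $k\le\ell^{1/4}$ the first $k$ denominators have product $(1+o(1))\,\ell!/(\ell-k)!$. By Lemma \ref{llt}, these paths contribute $(1+o(1))f_k(v)\Theta^{-k}\Gamma_\ell$. For any $k$ the contribution is at most $f_k(v)\Theta^{\ell-k}/\ell!$, by Lemma \ref{harmonic}. Now sum over $k$, using Proposition \ref{tails} for $k>\ell^{1/4}$.
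\end{proof}

\begin{lemma}
We have $\mu=n/2$.
\end{lemma}

\begin{proof}
Consider only pairs $(a,b)$ with $d=a+b+n+2$ divisible by $r$. For large $d$ we have $g_d(\ord_x)>0$, so $P_{a,b}>0$ by (\ref{ratio}). Apply Lemma \ref{uniform} to (\ref{twopoint}), for two large values of $b$ at a time. As the coefficients are nonnegative, there are numbers $p_a>0$ and $\varepsilon_a\in[0,n]$ such that
\[
P_{a,b}=(1+o(1))\,p_a\Gamma_{b+1},\qquad
\delta(a,b)=a+1+\varepsilon_a+o(1)
\]
as $b\to\infty$, \emph{uniformly in $a$}.

We now use the symmetry twice. Fix one large $b$ in each residue class and let $a\to\infty$. The equality $P_{a,b}=P_{b,a}$ shows that $p_a/\Gamma_{a+1}$ stays between two positive constants. Next, (\ref{delta}) gives $\varepsilon_a+\varepsilon_b\to n$ as both $a$ and $b$ tend to infinity. So $\varepsilon_a$ converges on each residue class modulo $r$, and the mean of the $r$ limits is $n/2$.

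Finally, the two expressions for $H_{a+1,b+1}$ give
\[
P_{a+1,b}\,\delta(a+1,b)=P_{a,b+1}\,\delta(b+1,a).
\]
Letting $b\to\infty$ yields $(a+2+\varepsilon_{a+1})\,p_{a+1}=\Theta p_a$. Hence
\[
p_a=\frac{\Theta^a\,a^{-n/2+o(1)}}{(a+1)!},
\]
and comparison with $\Gamma_{a+1}$ proves the lemma.
\end{proof}

Put $T=\Theta/m$. Combining the last lemma with Lemma \ref{llt} and Proposition \ref{descendant}, we arrive at our main result.

\begin{theorem}
\label{main}
Let $X$ be a Fano manifold of dimension $n$ and Picard number $\rho$, and let $\omega\in N^1(X)_\R$. There are positive numbers $T$, $C$, $C'$, a real class $\bar\beta$ of degree one, and a positive definite quadratic form $\mathfrak q$ on the real classes of degree zero, such that
\[
d!\,e^{\omega\cdot\beta}G_\beta
=T^d\,d^{-(n+\rho-1)/2}\bigl(Ce^{-\mathfrak q(\beta-d\bar\beta)/d}+o(1)\bigr)
\]
uniformly for $\beta\in\Lambda$ of degree $d\to\infty$. For $\beta\notin\Lambda$ we have $G_\beta=0$. For $d$ divisible by $r$,
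\[
d!\sum_{|\beta|=d}e^{\omega\cdot\beta}G_\beta\sim C'\,T^d\,d^{-n/2}.
\]
\end{theorem}

\section{Consequences for rays and for the quantum period}
\label{sec:cons}

By varying $\omega$ we can move the center of the Gaussian to any interior direction.

\begin{corollary}
Let $\beta\in\Lambda$ be interior to the cone spanned by the classes of free rational curves. There are $C_\beta,T_\beta>0$ such that
\[
G_{k\beta}\sim C_\beta\,\frac{T_\beta^{\,k}}{(k|\beta|)!}\;k^{-(n+\rho-1)/2}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{main} it suffices to find $\omega$ with $\bar\beta(\omega)=\beta/|\beta|$. The second formula of the theorem shows that $\log T(\omega)$ is convex. The first shows that $\bar\beta(\omega)$ is a subgradient at $\omega$. This subgradient is continuous in $\omega$, because the bounds of Proposition \ref{tails} are locally uniform. Hence $\log T$ is differentiable, with gradient $\bar\beta$.

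For a free class $\gamma$, repeating a path of class $\gamma$ in (\ref{pathsum}) gives
\[
\log T(\omega)\ge\omega\cdot\gamma/|\gamma|-C_\gamma ,
\]
with $C_\gamma$ independent of $\omega$. The function $\log T(\omega)-\omega\cdot\beta/|\beta|$ is unchanged when a multiple of $K_X$ is added to $\omega$. Since $\beta$ is interior to the cone spanned by finitely many free classes, this function tends to infinity on $N^1(X)_\R/\R K_X$. Any point where it is least has the required property.
\end{proof}

For $\omega=0$ the number $T$ is the A-model conifold value of \cite{ghikls}, and Theorem \ref{main} describes the quantum period $G_X(t)=\sum_dG_dt^d$.

\begin{corollary}
For every Fano manifold, $G_X(t)\sim C\,t^{-n/2}e^{Tt}$ as $t\to+\infty$, for some $C>0$. If $0<\nu<1/2$, there is $c>0$ such that
\[
\sum_{|d-Tt|\ge t^{1-\nu}}G_dt^d=O\bigl(e^{-ct^{1-2\nu}}\bigr)\,G_X(t).
\]
\end{corollary}

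\begin{proof}
The nonzero terms $G_dt^d$ are asymptotic to $C'd^{-n/2}(Tt)^d/d!$, with $d$ running over the multiples of $r$. Both statements follow from the usual tail bounds for the Poisson distribution of mean $Tt$.
\end{proof}

The second statement is the exponential concentration of \cite{hkl}, now without the hypothesis that $X$ has a Landau--Ginzburg model.

\begin{thebibliography}{99}

\bibitem{br} R. N. Bhattacharya and R. Ranga Rao, \emph{Normal Approximation and Asymptotic Expansions}, Wiley, 1976.

\bibitem{ckv} T. Coates, A. M. Kasprzyk and S. Veneziale, \emph{Machine learning the dimension of a Fano variety}, Nature Commun. 14 (2023); arXiv:2309.05473.

\bibitem{elm} L. Ein, R. Lazarsfeld and M. Musta\c t\u a, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem{ghikls} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li and Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.

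\bibitem{gathmann} A. Gathmann, \emph{Absolute and relative Gromov--Witten invariants of very ample hypersurfaces}, Duke Math. J. 115 (2002).

\bibitem{givental-toric} A. Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998.

\bibitem{gp} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{hkl} J. Hu, H.-Z. Ke and J. Lu, \emph{Exponential concentration for quantum periods via mirror symmetry}, arXiv:2605.16051.

\bibitem{hugtenburg} K. Hugtenburg, \emph{On the quantum differential equations for a family of non-K\"ahler monotone symplectic manifolds}, arXiv:2402.10867.

\bibitem{knutson} A. Knutson, \emph{A compactly supported formula for equivariant localization, and, simplicial complexes of Bia\l ynicki-Birula decompositions}, arXiv:0801.4092.

\bibitem{kodaira} K. Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. 85 (1963).

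\bibitem{kollar} J. Koll\'ar, \emph{Which are the simplest algebraic varieties?}, Bull. Amer. Math. Soc. 38 (2001).

\bibitem{km} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem{lp} Y.-P. Lee and R. Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, Amer. J. Math. 126 (2004).

\bibitem{lly} B. Lian, K. Liu and S.-T. Yau, \emph{Mirror principle I}, Asian J. Math. 1 (1997).

\bibitem{openai} OpenAI, \emph{The generalized Mukai conjecture}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{wu} J. Wu, \emph{Point descendants and symplectic deformations}, arXiv:2612.42605.

\end{thebibliography}
\end{document}
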